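\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{{\mathbb H}^2}
\newcommand{\Hs}{{\mathbb H}^3}
\newcommand{\TT}{\mathbb T}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Rvol}{{\rm Vol}_R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\eproof{$\Box$ \medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\bf Convergence of the gradient flow of renormalized volume and the window frame conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every flowline of the Weil-Petersson gradient flow of renormalized volume on a space of convex cocompact hyperbolic 3-manifolds converges in the Weil-Petersson completion. If the boundary is incompressible, the nodes of the limit are exactly the window frame, as conjectured by Bridgeman, Brock and Bromberg, and we find the rate at which each is pinched. If the boundary is compressible, the flow pinches a compressible curve in finite time.
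\end{abstract}

\section{Introduction}

The Schwarzian derivative of the uniformization of the conformal boundary defines a vector field $V$ on the space $CC(N)$ of convex cocompact structures on a 3-manifold $N$. It is the Weil-Petersson gradient of $-\Rvol$, where $\Rvol$ is renormalized volume. Bridgeman, Brock and Bromberg introduced its flow in \cite{BBB1}. In \cite{BBB2} they showed that for (relatively) acylindrical $N$ a surgered flow converges to the structure $M_{\rm geod}$ with totally geodesic convex core boundary. Bridgeman, Bromberg and Vargas Pallete \cite{BBV} proved that the flow itself converges to $M_{\rm geod}$, and with Wang \cite{BBVW} they proved the analogue for Weil-Petersson quasicircles.

In all of these settings $V$ has a unique zero. For other manifolds it has no zero or a continuum of zeros. When $\partial N$ is incompressible, \cite[Conjecture 1.3]{BBB2} predicts that a simple closed curve on $\partial N$ has length tending to zero in the 3-manifold exactly when it belongs to the window frame. In this paper we prove this conjecture, and we also describe the flow when the boundary is compressible.

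\subsection{Flow on a general deformation space}

Let $N$ be a compact oriented hyperbolizable 3-manifold whose boundary components have genus at least two. Let $S$ be a non-empty union of components of $\partial N$, and fix a conformal structure $X$ on $\partial N-S$. Each $Y\in\Teich(S)$ determines a convex cocompact manifold $M_Y=\Hs/\Gamma_Y$ with conformal boundary $X\sqcup Y$. Write $\Omega_Y$ for the part of the domain of discontinuity lying over $Y$. The Schwarzians of the universal covering maps of the components of $\Omega_Y$ descend to a holomorphic quadratic differential $\phi_Y$ on $Y$, and
$$V(Y)=-\left[\bar\phi_Y/\rho_Y\right],$$
where $\rho_Y$ is the hyperbolic area form. Along a flowline $Y_t$ we write $M_t$ and $\phi_t$.

Suppose that $S$ is incompressible. A closed curve on $S$ is {\em cylindrical} if it is an end of an essential, possibly singular, annulus with both ends in $S$. By the characteristic submanifold theorem \cite{JS,Joh}, there is a compact incompressible subsurface $W\subseteq S$, possibly with annular components, such that an essential closed curve is cylindrical if and only if it is homotopic into $W$. The {\em window frame} $\tau$ is the set of isotopy classes of components of $\partial W$ (see \cite{Th} for $S=\partial N$). Equivalently, $\tau$ consists of the simple cylindrical curves that cross no cylindrical curve. The {\em valence} of a curve is the number of components of $\Omega_Y$ preserved by its holonomy. It is at least two exactly when the curve is cylindrical.

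Our main result is as follows.

\begin{theorem}\label{main}
Let $S$ be incompressible with window frame $\tau$. Every flowline $Y_t$ of $V$ is defined for all $t\ge0$ and has the following properties.
\begin{enumerate}
\item $Y_t$ converges in the Weil-Petersson completion to a surface $\hat Y$ whose set of nodes is $\tau$, and $\phi_t\to0$ uniformly on the $\epsilon$-thick part for every $\epsilon>0$.
\item The length in $M_t$ of an essential simple closed curve $\gamma\subset S$ tends to $0$ if $\gamma\in\tau$, to $\infty$ if $\gamma$ crosses $\tau$, and to $\ell_\gamma(\hat Y)\in(0,\infty)$ otherwise.
\item Let $\alpha\in\tau$ have valence $n$. If $n=2$ then $t\,\ell_\alpha(Y_t)$ converges to a positive number. If $n\ge3$ then
$$\lim_{t\to\infty}\frac{\log\ell_\alpha(Y_t)}{t}=-\frac12\left(1-\frac4{n^2}\right).$$
\end{enumerate}
\end{theorem}

For $S=\partial N$, part (2) contains the window frame conjecture. If $\tau=\emptyset$, the limit is a zero of $V$ in $\Teich(S)$. For relatively acylindrical $(N;S)$ this is the main theorem of \cite{BBV}. For $N$ a product and $S=\partial N$ it says that every quasifuchsian manifold flows to a single Fuchsian manifold.

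The proof uses neither Thurston's bounded image theorem nor McMullen's contraction theorem for the skinning map \cite{McM1}, and it does not assume that $M_{\rm geod}$ exists. So it also gives the alternative proof of the existence of $M_{\rm geod}$ asked for in \cite{BBV}.

\begin{theorem}\label{compressible}
Let $S$ be compressible. Every flowline has a finite maximal time $T$. As $t\to T$ it converges in the Weil-Petersson completion to a surface with at least one node. Each node $\alpha$ is compressible and satisfies $\ell_\alpha(Y_t)^2\sim4\pi^2(T-t)$.
\end{theorem}

Thus a flowline either converges to a structure that is totally geodesic facing $S$, or pinches the boundary of an essential annulus or disk. This is the alternative proposed in \cite[Conjecture 1.2]{BBB2}, and no surgery is needed. We do not treat manifolds $N$ with cusps, continue the flow past time $T$, or study how $\hat Y$ depends on $Y_0$.

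\subsection{The model flow}

From \cite{BBV} we take the idea of following the ratio $c$ of the complex length of a short curve to its length on $Y$, and of deriving a model flow for $c$ from Gardiner's formula. In our setting several short curves can share an axis in $\Hs$. Their collars give $n$ annuli in the quotient torus of this axis, and a volume bound shows that the annuli fill almost all of the torus. The model flow equalizes them, so that $c\to2/n$ and the logarithmic derivative of length tends to $(4/n^2-1)/2$. Hence curves of valence one open up, and curves of valence at least three close exponentially fast.

Valence two is neutral for the model, and it occurs both on the frame and inside the window. We separate these cases with a monotonicity formula (Theorem \ref{monotone}): if the Schwarzian is small along the two ends of an essential annulus, then the sum of their lengths does not increase. This bounds all lengths inside the window. On the frame, a definite defect in the Bers inequality makes $1/\ell$ grow linearly.

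\section{Weil-Petersson geometry}

We write $\|\phi(z)\|=|\phi(z)|/\rho_Y(z)$, and $\|\phi\|_p$ for the $L^p$-norm of this function. The Weil-Petersson completion of $\Teich(S)$ is the augmented Teichm\"uller space \cite{Masur}. The stratum $\mathcal S_\tau$ of surfaces with nodes $\tau$ is the product of the Teichm\"uller spaces of the components of $S-\tau$. The completion is CAT(0), the closure of $\mathcal S_\tau$ is convex, and the distance to it tends to zero with the lengths of the curves in $\tau$ \cite{Wolpert}. A dot denotes the derivative along $V$.

\subsection{Length functions}

Let $\alpha$ be a primitive closed geodesic on $Y$ of length $\ell$. Realize the universal cover as the strip $|\Im\zeta|<\pi/2$, with metric $|d\zeta|/\cos(\Im\zeta)$, so that $\R$ covers $\alpha$. Let $f$ be the covering map from the strip to a component of $\Omega_Y$. In this coordinate $\phi=\{f,\zeta\}+\frac12$, where $\{\,,\}$ is the Schwarzian derivative.

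If $\alpha$ is not null-homotopic in $N$, we put the repelling and attracting fixed points of its holonomy $g$ at $0$ and $\infty$. If $\alpha$ is simple and compressible, it lifts to an essential simple closed curve in $\Omega_Y$, and we choose limit points $0$ and $\infty$ on its two sides. In both cases $f=e^h$, where $h(\zeta+\ell)=h(\zeta)+L$. In the first case $L$ is the complex length of $\alpha$, and $\Re L$ is its length in $M_Y$. In the second case $L=\pm2\pi i$. Set
$$c=L/\ell,\qquad m=1/\ell,\qquad Z=2/L,\qquad u=\Re Z.$$
We add subscripts when the curve needs to be named.

In the first case $w=(\log z)/L$ is a flat coordinate on the torus $\TT=\CC^*/\langle g\rangle$, with periods $1$ and $\pi iZ$. So $\TT$ has area $\pi u$. The formulas of Gardiner \cite{Gardiner} and Miyachi \cite{Miyachi} (see \cite[Section 2.1]{BBV}) read
\begin{equation}\label{gardiner}
d\ell(\mu)=\frac2\pi\Re\int_{0<\Re\zeta<\ell}\mu\,|d\zeta|^2,\qquad dZ(\mu)=-\frac2\pi\int_\TT\mu\,|dw|^2 .
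\end{equation}
Here $\mu$ is written in the coordinate of integration and is zero off $\Omega_Y$.

Take $\mu=-\bar\phi\cos^2(\Im\zeta)$. The integral of $\phi$ over a horizontal period does not depend on the height, and $\{f,\zeta\}=(h''/h')'-\frac12(h''/h')^2-\frac12h'^2$. Therefore
\begin{equation}\label{ldot}
\dot\ell=-\Re\int_0^\ell\phi\,d\zeta=\frac12\Re\int_0^\ell\left(h'^2+(h''/h')^2-1\right)d\zeta .
\end{equation}

\begin{lemma}\label{riccati}
Suppose that $\alpha$ is not null-homotopic in $N$ and that $\|\phi(z)\|\le\eta$ along $\alpha$, where $0<\eta\le1/8$. Then $|h'-1|\le2\eta$ on $\R$. In particular $|c-1|\le2\eta$.
\end{lemma}

{\bf Proof:} The functions $r_\pm=\pm h'/2-h''/(2h')$ are distinct periodic solutions of the Riccati equation $r'=\frac14-\frac12\phi-r^2$ on $\R$. Since $\eta-\eta^2>\eta/2$, this equation points strictly into the disk $|r-\frac12|\le\eta$ along its boundary, and strictly out of the disk $|r+\frac12|\le\eta$. So its period map is a non-trivial M\"obius transformation with one fixed point in each disk. Thus one of $r_\pm$ stays in each disk, and $h'=r_+-r_-$ stays within $2\eta$ of $1$ or of $-1$. As $\Re L>0$, the first case holds. \eproof

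\subsection{Collars}

Fix $\epsilon_0>0$ smaller than the systole of $X$, and small enough for the universal estimates below. A simple closed geodesic on $Y$ is {\em short} if its length is less than $\epsilon_0$. In the coordinate $\xi=\zeta/\ell$ put
$$F(\xi)=h(\ell\xi)/L,\qquad d(\xi)=\pi m/2-|\Im\xi|,$$
so that $F(\xi+1)=F(\xi)+1$. By the collar lemma, the regions $\{d>1\}$ of the short geodesics project to disjoint embedded annuli in $Y$. The {\em collar} of $\alpha$ will mean the image of $\{d\ge2\}$. An essential loop of length less than $\epsilon_0$ lies in the collar of a short geodesic. If the injectivity radius tends to zero along a sequence of points, then they lie in collars with $\ell\to0$ and $d\to\infty$.

For compressible curves, an estimate of the following kind is due to Cremaschi and Giovannini \cite{CG}.

\begin{lemma}\label{collar}
On the collar of a short geodesic we have, with universal constants,
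$$|F'-1|\le Ce^{-2\pi d},\qquad \left|\phi-\tfrac12(1-c^2)\right|\cos^2(\Im\zeta)\le Cd^2e^{-2\pi d}.$$
Furthermore $\dot\ell/\ell=\frac12(\Re c^2-1)+O(\ell^2)$. If the geodesic is incompressible then $|c|\le3$.
\end{lemma}

{\bf Proof:} Two points of $\{d>1\}$ with the same image under $F$ project to the same point of $Y$. So they differ by an integer, and hence are equal. By Koebe's theorem, $|F''/F'|\le8$ on $\{d\ge3/2\}$.

The non-vanishing periodic functions $(F(\xi+s)-F(\xi))/s$, for $0<s\le1$, deform $F'$ to the constant $1$. Hence $F'$ has winding number zero, and the Fourier series of $F''/F'$ has no constant term. It follows that $F''/F'$ and its derivative are $O(e^{-2\pi d})$ on $\{d\ge2\}$. Integrating from $\R$, where $F'$ has mean one, gives the first estimate.

In the incompressible case the collar embeds in $\TT$ with area $\pi m+O(1)$. So $u\ge m-O(1)$ and $|L|\le2/u\le3\ell$. In particular $L$ is bounded in both cases. The second estimate now follows from
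$$\phi=\tfrac12(1-c^2F'^2)+m^2\{F,\xi\},\qquad\cos(\Im\zeta)\le\ell d.$$
Evaluating it at $d=\pi m/2$ and using \eqref{ldot} gives the formula for $\dot\ell$. \eproof

\section{Limits of the flow}

We use three known facts.

\begin{theorem}\label{facts}\mbox{}
\begin{enumerate}
\item {\rm(\cite{TT,KS})} $d\Rvol(\mu)=\Re\int_Y\phi_Y\mu$. Hence $\frac{d}{dt}\Rvol(M_t)=-\|\phi_t\|_2^2$.
\item {\rm(\cite{Nehari,KM})} If $\Omega_Y$ has injectivity radius $r$ at $z$, then $\|\phi_Y(z)\|\le\frac32\coth^2(r/2)$. If $\|\phi_Y\|_\infty\le\frac12$, then the components of $\Omega_Y$ are simply connected.
\item {\rm(\cite{BC,BBB1})} Suppose that every compressible curve on $X\sqcup Y$ has length at least $\epsilon_0$. Then the length of the bending lamination, and the difference between $\Rvol(M_Y)$ and the convex core volume, are bounded in terms of $\epsilon_0$ and $\chi(\partial N)$.
\end{enumerate}
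\end{theorem}

For a short compressible curve $c=\pm2\pi i/\ell$, so Lemma \ref{collar} gives
\begin{equation}\label{neck}
\frac{d}{dt}\ell^2=-4\pi^2+O(\ell^2)\le-30 .
\end{equation}
A flowline on which such a curve appears therefore has a finite maximal time. If none ever appears, then $\|\phi_t\|_\infty$ is bounded, and the flowline is defined for all $t\ge0$ because the Teichm\"uller metric is complete.

{\em Until Section \ref{final}, $Y_t$ is a flowline defined for all $t\ge0$, and constants may depend on it.} We do not yet assume that $S$ is incompressible. All short curves on $Y_t$ are incompressible, and $\|\phi_t\|_\infty$ is bounded. By Theorem \ref{facts}, $\Rvol(M_t)$ is bounded, so $\int_0^\infty\|\phi_t\|_2^2\,dt<\infty$. The volume of the 1-neighborhood $C_1(M_t)$ of the convex core is also bounded, since it exceeds the core volume by a linear function of $\chi(\partial N)$ and the bending length.

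\begin{lemma}\label{thick}
For every $\epsilon>0$, the supremum of $\|\phi_t(z)\|$ over the $\epsilon$-thick part of $Y_t$ tends to zero.
\end{lemma}

{\bf Proof:} Fix $\eta>0$. We claim that there is a $\sigma>0$ with the following property. If $\|\phi_t\|\ge\eta$ at an $\epsilon$-thick point and $|s-t|\le\sigma$, then $\|\phi_s\|\ge\eta/2$ at an $\epsilon/2$-thick point.

Otherwise take counterexamples with $s_k-t_k\to0$. Let $f_k$ be the covering map from the unit disk at time $t_k$, sending $0$ to the given point and normalized to have the 2-jet of the identity there. The $f_k$ are univalent on a fixed disk about $0$, so a subsequence converges near $0$ to a univalent map. The flow provides quasiconformal conjugacies $\psi_k$ from time $t_k$ to time $s_k$, with dilatation tending to one. We may normalize $\psi_k$, and its lift $\tilde\psi_k$ to the disk, to converge to the identity. The covering maps $\psi_k f_k\tilde\psi_k^{-1}$ at time $s_k$ then have the same limit near $0$ as the $f_k$. So the Schwarzians at $0$ have the same limit. Conjugating deck transformations by $\tilde\psi_k$ shows that the injectivity radius at time $s_k$ is at least $\epsilon-o(1)$. This proves the claim.

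If the lemma failed, the claim and the mean value inequality would bound $\|\phi_s\|_2$ from below on infinitely many disjoint intervals of length $\sigma$. This contradicts the integrability of $\|\phi_s\|_2^2$. \eproof

\begin{lemma}\label{geom}
Assume that $S$ is incompressible. Let $t_k\to\infty$, and normalize $\Gamma_k=\Gamma_{Y_{t_k}}$ so that uniformizing maps $f_k\colon\Hp\to\Omega_k\subset\Omega_{Y_{t_k}}$ converge to a non-constant map. Suppose that the injectivity radius of $Y_{t_k}$ at the image $z_k$ of a fixed point of $\Hp$ is bounded below. Then a subsequence of $\Gamma_k$ converges geometrically to a Kleinian group $G$ such that:
\begin{enumerate}
\item The components of $\Omega(G)$ are the Carath\'eodory limits of components of $\Omega(\Gamma_k)$, and those coming from $S$ are round disks. The pointed limit of $(Y_{t_k},z_k)$ is a finite area component of $\Omega(G)/G$.
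\item If $\gamma_k\in\Gamma_k$ converges to an element preserving a component $\lim\Omega_k'$ of $\Omega(G)$, then $\gamma_k$ preserves $\Omega_k'$ for large $k$.
\item Either $\Omega(G)$ consists of two round disks coming from $S$, or $G$ is conjugate to a member of a countable set $\mathcal G$ of groups that depends only on $X$.
\end{enumerate}
\end{lemma}

{\bf Proof:} Non-trivial elements of $\Gamma_k$ converging to the identity would preserve $\Omega_k$ and give loops at $z_k$ of length tending to zero. So a subsequence converges to a discrete torsion-free group $G$. The surfaces $Y_{t_k}$ have fixed area, so $G$ contains a lattice of the disk $\lim\Omega_k$ and is non-elementary.

The volume bound on $C_1(M_t)$ bounds the injectivity radius on the convex cores from above. Hence the limit sets converge to that of $G$ (compare \cite[Chapter 2]{McM2}). Indeed, if $\lambda$ is a limit of limit points of $\Gamma_k$, then $G$ has bounded injectivity radius along a ray ending at $\lambda$, so $\lambda\notin\Omega(G)$. The other inclusion follows from the density of loxodromic fixed points. The 1-neighborhood of the convex core of $\Hs/G$ has finite volume, so $G$ is geometrically finite.

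Since the groups and the limit sets converge, compact subsets of $\Omega(G)/G$ embed almost isometrically in $X\sqcup Y_{t_k}$. Thus each component of $\Omega(G)/G$ is a copy of a component of $X$ or a limit of thick parts of $Y_{t_k}$. In the second case its Schwarzian vanishes by Lemma \ref{thick}. This gives (1). For (2), note that $\gamma_k\Omega'_k$ meets $\Omega_k'$ for large $k$.

For (3), remove from $\Hs/G$ the open half-spaces over the round disks coming from $S$. Unless two of these disks are complementary, what remains is a 3-manifold with totally geodesic boundary. Its double is geometrically finite, and its conformal boundary consists of copies of components of $X$ and their mirror images, or is empty. There are only countably many such doubles. Indeed, there are countably many pared homeomorphism types, and in each type the manifold is determined by its marked conformal boundary, by Marden's isomorphism theorem \cite{Marden} and Mostow-Prasad rigidity. Finally, $G$ is a finitely generated subgroup of the group of the double. \eproof

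\section{Bounding the auxiliary term}

Let $\alpha$ be a primitive closed geodesic with holonomy $g\ne1$, normalized as above. The stabilizer of its axis is a cyclic group $\langle g_0\rangle$, with $g=g_0^p$ for some $p\ge1$. A {\em sheet} of $\alpha$ is a lift to $\Omega_Y$, with endpoints $0$ and $\infty$, of a primitive closed geodesic of $Y$. A sheet is {\em short} if that geodesic is short.

Suppose that $\alpha$ is short. The collars of its short sheets project to disjoint essential annuli in $\TT_0=\CC^*/\langle g_0\rangle$, one for each geodesic involved. These annuli are parallel. So each of the geodesics, suitably oriented, has holonomy $g$ and complex length $L$, and contributes $p$ sheets. In particular there are at most $\frac32|\chi(S)|p$ short sheets. We index them by $j$.

The next proposition bounds the part of $\TT$ outside these collars. It replaces the analysis of the auxiliary term in \cite[Section 5]{BBV}.

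\begin{prop}\label{fill}
If $\alpha$ is short on $Y_t$, then $p\,m_\alpha\le\frac54u$ and $\left|u-\sum_jm_j\right|\le Cp$.
\end{prop}

{\bf Proof:} In the coordinate $w$, the torus $\TT_0$ is foliated by horizontal circles of length one and has height $A=\pi u/p$. Each collar in it has area $\pi m_j+O(1)$, with a universal error. This gives the first inequality and the upper bound on $\sum m_j$.

Let $\epsilon_3\le1$ be a Margulis constant, and define $R$ by $|L|e^R=\epsilon_3$. Since $|L|\le3\epsilon_0$, we may assume that $R\ge2$. Give a point of $\Hs$ the coordinates $(w,r)$ if it lies at distance $r$ from the axis of $g$, on the perpendicular ray ending at $e^{Lw}$. The volume form is $|L|^2\sinh r\cosh r\,|dw|^2dr$. The metric on a level surface of $r$ is at most $|L|\cosh r\,|dw|$. So $g$ moves points with $r\le R$ by at most $\epsilon_3$, and the quotient of this tube by $\langle g_0\rangle$ embeds in $M_t$.

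The rays ending at limit points lie in the convex hull. Hence, if $w$ is within flat distance one of a limit point and $R-1\le r\le R$, then $(w,r)$ projects into $C_1(M_t)$. The volume bound therefore bounds the area of the 1-neighborhood of the limit set in $\TT_0$.

Let $K\subset\R/A\mathbb Z$ be the set of heights of limit points. By the above, the $\frac12$-neighborhood of $K$ has bounded measure. So $K$, together with its complementary intervals of length at most $\pi/\epsilon_0$, has bounded measure.

A longer complementary interval $I$ gives a flat cylinder of modulus $|I|$ that misses the limit set. By the Schwarz lemma, its middle circle has hyperbolic length at most $\pi/|I|<\epsilon_0$. So this circle lies in the collar of a short sheet, and $\pi m_j\ge|I|$. Two different intervals give different collars, because both annuli between their middle circles contain limit points. Thus $A\le C+\pi\sum m_j$, where the sum is over the collars in $\TT_0$. Multiplying by $p/\pi$ finishes the proof. \eproof

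\begin{corollary}\label{Zdot}
If $\alpha$ is short on $Y_t$, then $\dot Z=\frac12\sum_jm_j(1-\bar c_j^{\,2})+O(p)$.
\end{corollary}

{\bf Proof:} Apply \eqref{gardiner} to $\mu=-\bar\phi/\rho$. The complement of the collars in $\TT$ has area $O(p)$, and $\mu$ is bounded. By Lemma \ref{collar}, the integral over the $j$th collar is
$$-\int\bar\phi\cos^2(\Im\zeta)\,F'^2\,|d\xi|^2=-\frac{1-\bar c_j^{\,2}}2\cdot\frac{\pi m_j}2+O(1).$$
\eproof

\section{The vector field at a short curve}

For a short curve $\alpha$ of length $\ell$, write
$$Z=u(1+ix),\qquad y_j=\frac{m_j}u,\qquad s=\sum_jy_j^3,\qquad\kappa=\frac{1-x^2}{(1+x^2)^2},$$
and let $y=m_\alpha/u$. Then $c_j=2y_j/(1+ix)$ and $\Re c_j^2=4\kappa y_j^2$. By Proposition \ref{fill}, $p/u=O(\ell)$ and $\sum y_j=1+O(\ell)$. So Corollary \ref{Zdot} becomes
$$\dot Z/u=\tfrac12-2s(1-ix)^{-2}+O(\ell).$$
Separating real and imaginary parts and using Lemma \ref{collar}, we get
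\begin{align}
\dot x&=-\frac x2-\frac{2sx}{1+x^2}+O\big(\ell(1+|x|)\big),\label{xdot}\\
\dot y/y&=2\kappa(s-y^2)+O(\ell),\label{ydot}\\
\dot m_\alpha/m_\alpha&=\tfrac12-2\kappa y^2+O(\ell).\label{mdot}
\end{align}
The constants do not depend on $\alpha$ or $t$. With a single sheet and no error terms, this is the model flow of \cite{BBV} on the circle $|c-1|=1$.

\begin{prop}\label{trap}
Let $n\ge2$, and let $\mathcal A$ be a set of simple closed curves, each of which has at most $n$ short sheets whenever it is short. Suppose that $t_k\to\infty$, $\alpha_k\in\mathcal A$ and $\ell_{\alpha_k}(Y_{t_k})\to0$. Then every accumulation point of $c_{\alpha_k}(t_k)$ lies in the real interval $[2/n,1]$.
\end{prop}

{\bf Proof:} Fix $0<\eta\le1/(4n)$ and let
$$\mathcal R=\left\{|x|\le\eta,\ \ \tfrac1n-\eta\le y\le\tfrac12+\eta\right\}.$$
We have $s\ge1/n^2-O(\ell)$ and $s\le y^3+(1-y)^3+O(\ell)$. The second bound can be written as $s-y^2\le-(1-y)(2y-1)+O(\ell)$. Also $\kappa\ge4/5$ when $|x|\le\eta$. By \eqref{xdot}--\eqref{mdot} there is an $\epsilon\in(0,\epsilon_0)$ such that the following hold for $\alpha\in\mathcal A$ while $\ell_\alpha\le\epsilon$.
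\begin{itemize}
\item If $|x|\ge\eta$, then $\dot x/x\le-1/4$.
\item If $|x|\le\eta$ and $y\le\frac1n-\eta$, then $\dot y/y\ge\eta/n$.
\item If $|x|\le\eta$ and $\frac12+\eta\le y\le\frac34$, then $\dot y/y\le-\eta/2$.
\item If $|x|\le\eta$ and $y\ge\frac34$, then $\dot m_\alpha/m_\alpha\le-1/4$.
\end{itemize}
So $\mathcal R$ is forward invariant while $\ell_\alpha\le\epsilon$. Moreover, if $\ell_\alpha\le\epsilon$ for all large $t$, then $(x,y)$ eventually enters $\mathcal R$. Indeed, from some time on $|x|\le\eta$. As $m_\alpha\ge1/\epsilon$, the last item forces $y<3/4$ at some later time, and then the middle two items apply.

By Lemmas \ref{thick} and \ref{riccati} there is a $t_1$ such that, for $t\ge t_1$, every curve of length exactly $\epsilon$ has $c$ so close to $1$ that $(x,y)\in\mathcal R$. Consider $\alpha\in\mathcal A$ with $\ell_\alpha\le\epsilon$ at a time $t\ge t_1$. If $\ell_\alpha=\epsilon$ at some time in $[t_1,t]$, then $(x,y)\in\mathcal R$ at time $t$. Otherwise $\alpha$ is one of the finitely many curves that are short at time $t_1$. Each of these either reaches length $\epsilon$ later, or stays shorter and enters $\mathcal R$.

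Hence for all large $t$, every curve in $\mathcal A$ of length at most $\epsilon$ has $(x,y)\in\mathcal R$. Since $c=2y/(1+ix)$ and $\eta$ is arbitrary, the proposition follows. \eproof

\begin{corollary}\label{incomp}
If some flowline is defined for all $t\ge0$, then $S$ is incompressible. Furthermore, there is an $\epsilon_1>0$ such that for all large $t$ every simple closed geodesic on $Y_t$ shorter than $\epsilon_1$ is cylindrical.
\end{corollary}

{\bf Proof:} There is a $t_0$ after which a curve of length $\epsilon_0/2$ has $y>5/12$. Such a curve has $p\le2$, by Proposition \ref{fill}. The number $p$ depends only on the curve, and only finitely many curves are short at time $t_0$. So $p$ is bounded over all curves that are shorter than $\epsilon_0/2$ at some time $t\ge t_0$. Proposition \ref{trap} therefore applies to these curves, with some $n$. With Lemmas \ref{collar} and \ref{thick} it gives
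$$\limsup_{t\to\infty}\|\phi_t\|_\infty\le\tfrac12\left(1-4/n^2\right)<\tfrac12 .$$
By Theorem \ref{facts}(2), $S$ is incompressible.

Each component of $\Omega_Y$ is now a Jordan domain and contains at most one sheet of a given curve. Suppose that curves $\alpha_k$ of valence one have lengths tending to zero at times $t_k\to\infty$. Then $y\to1$ by Proposition \ref{fill}, while $y\to1/2$ by Proposition \ref{trap} with $n=2$. This is a contradiction. \eproof

\section{Lengths in the window}

From now on $S$ is incompressible. Let $\alpha$ be any primitive closed geodesic, and let $\Omega_j$ be the components of $\Omega_Y$ that contain its sheets. There are finitely many, since the convex hulls of the boundaries of the components form a locally finite family. The $\Omega_j$ project to essential annuli in $\TT_0$, any two of which are equal or disjoint. As before, all sheets have holonomy $g$ and complex length $L$, and their number is the valence of $\alpha$.

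The annuli $\Omega_j/\langle g\rangle$ are disjoint in $\TT$, and $F_j'$ has mean one on horizontal periods. Comparing areas gives the Bers inequality (compare \cite{McM1}) with a remainder:
\begin{equation}\label{bers}
u-\sum_jm_j\ \ge\ \frac1\pi\sum_j\int|F_j'-1|^2\,|d\xi|^2 .
\end{equation}
Here the sum is over all sheets, and each integral is over one period of the full strip.

\begin{lemma}\label{cross}
Suppose that lifts $\tilde\alpha$ and $\tilde\beta$ of cylindrical geodesics cross in a component $\Omega_1$. Then both have valence two, and their second sheets lie in a common component and cross there.
\end{lemma}

{\bf Proof:} Let $\tilde\beta'\subset\Omega_2$ be another sheet of $\tilde\beta$. The closure of $\tilde\beta\cup\tilde\beta'$ is a Jordan curve which $\tilde\alpha$ crosses once, so it separates the endpoints of $\tilde\alpha$. Every other sheet of $\tilde\alpha$ must therefore cross $\tilde\beta'$, and so lies in $\Omega_2$. Thus $\alpha$ has valence two. By symmetry so does $\beta$. \eproof

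The lemma has two consequences. First, if $\beta$ is simple and has valence two, then the geodesic $\beta'$ covered by its second sheet is simple, since a self-crossing of $\beta'$ would give one of $\beta$. Second, every sheet of a curve $\alpha\in\tau$ covers a curve in $\tau$, since a cylindrical curve crossing that sheet would give one crossing $\alpha$.

\begin{theorem}\label{monotone}
Let $\beta_1$ and $\beta_2$ be the geodesics covered by two distinct sheets of a curve. If $\|\phi(z)\|\le1/8$ on $\beta_1\cup\beta_2$, then $\dot\ell_{\beta_1}+\dot\ell_{\beta_2}\le0$.
\end{theorem}

{\bf Proof:} Let $\ell_j=\ell_{\beta_j}$ and $a_j=h_j'-1$, and let $I_j$ be the integral of $|a_j|^2/\pi$ over one period of the strip. The mean of $a_j$ on a horizontal period is $(L-\ell_j)/\ell_j$. So in the metric $|dz/z|$ the $j$th annulus has area
$$\int|h_j'|^2\,|d\zeta|^2=\pi(2\Re L-\ell_j+I_j).$$
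The two annuli are disjoint in a torus of area $2\pi\Re L$. Hence
\begin{equation}\label{area}
2\Re L-\ell_1-\ell_2\le-I_1-I_2 .
\end{equation}
By Lemma \ref{riccati}, $|h_j'|\ge3/4$ on $\R$. So \eqref{ldot} gives
$$\dot\ell_j=\Re L-\ell_j+\frac12\Re\int_0^{\ell_j}\left(a_j^2+\frac{a_j'^2}{h_j'^2}\right)\le\Re L-\ell_j+\int_0^{\ell_j}\left(|a_j|^2+|a_j'|^2\right).$$
Write $a_j=\sum b_ke^{ik\zeta}$, where $k\in2\pi\mathbb Z/\ell_j$. Then
$$I_j=\ell_j\sum|b_k|^2\frac{\sinh\pi k}{\pi k}\ge\ell_j\sum|b_k|^2(1+k^2)=\int_0^{\ell_j}\left(|a_j|^2+|a_j'|^2\right).$$
Thus $\dot\ell_j\le\Re L-\ell_j+I_j$. Add these two inequalities and apply \eqref{area}. \eproof

\begin{prop}\label{window}
If $\beta$ is simple and has valence two, then $\ell_\beta(Y_t)$ converges to a finite limit. There is an $\epsilon_2>0$ such that, for all large $t$, every essential simple closed curve not in $\tau$ has length at least $\epsilon_2$ on $Y_t$.
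\end{prop}

{\bf Proof:} We first show that $\|\phi_t\|\to0$ uniformly on $\beta\cup\beta'$. By Lemma \ref{thick} we need only consider points whose injectivity radius tends to zero. These lie in collars of curves $\alpha_k$ whose lengths tend to zero, and the $\alpha_k$ are cylindrical by Corollary \ref{incomp}. As $\beta$ and $\beta'$ are simple, $\alpha_k$ equals or crosses one of them. So $\alpha_k$ has valence two, by Lemma \ref{cross}. Proposition \ref{trap} gives $c_{\alpha_k}\to1$, and Lemma \ref{collar} then shows that $\|\phi_t\|\to0$ at these points.

By Theorem \ref{monotone}, $\ell_\beta+\ell_{\beta'}$ is eventually non-increasing. By Lemma \ref{riccati}, $\ell_\beta/\ell_{\beta'}=c_{\beta'}/c_\beta\to1$. Hence $\ell_\beta$ converges.

Choose finitely many non-peripheral simple curves $\beta_i$ in $W$ such that every non-peripheral simple curve in $W$ crosses one of them. Each $\beta_i$ is crossed by a cylindrical curve, so it has valence two and bounded length. For large $t$, a curve shorter than $\epsilon_1$ is cylindrical, so it lies in $\tau$ or crosses some $\beta_i$. In the second case the collar lemma bounds its length from below. \eproof

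\section{Limits at the window frame}

Fix $\alpha\in\tau$ of valence $n$. Its sheets lie in components $\Omega_1,\dots,\Omega_n$ and cover curves $\alpha=\alpha_1,\dots,\alpha_n$ of $\tau$.

\begin{prop}\label{pinch}
As $t\to\infty$, we have $\ell_\alpha(Y_t)\to0$ and $c_j\to2/n$ for each $j$.
\end{prop}

{\bf Proof:} Suppose that $\ell_\alpha\ge\epsilon$ at times $t_k\to\infty$. The curves of $\tau$ are disjoint, so by Proposition \ref{window} the geodesic $\alpha$ stays in a fixed thick part. Hence $c_1\to1$, by Lemmas \ref{thick} and \ref{riccati}. By \eqref{bers}, $\ell_j\ge1/u\ge|L|/2$. So every $\alpha_j$ stays in a fixed thick part and every $c_j\to1$. Thus $m_j/u\to1/2$, and \eqref{bers} forces $n=2$. By Proposition \ref{window} the lengths $\ell_j$ are bounded.

Parameterize the two sheets so that $|f_j(0)|=1$. Since $h_j'(0)\to1$, the univalent maps $f_j$ subconverge to non-constant maps. By Lemma \ref{geom}, $\Omega_1$ and $\Omega_2$ converge to disjoint round disks. Both are invariant under the loxodromic limit of $g$, so they are complementary. The limiting lattice of the first disk contains a hyperbolic element whose axis crosses the limit of the first sheet. This element also preserves the second disk. By Lemma \ref{geom}(2) it is a limit of elements preserving both $\Omega_1$ and $\Omega_2$. So a cylindrical curve crosses $\alpha$, which contradicts $\alpha\in\tau$.

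Hence all the $\ell_j$ tend to zero. Proposition \ref{trap} gives $x\to0$ and $\liminf y_j\ge1/n$ for each $j$. Since $\sum y_j\le1$, we get $y_j\to1/n$. \eproof

For $n=2$ we need to know the defect $\omega=u-m_1-m_2$ in the Bers inequality.

\begin{lemma}\label{width}
If $n=2$, then $\omega(t)$ converges to a limit $\omega_\infty\in(0,\infty)$.
\end{lemma}

{\bf Proof:} By Propositions \ref{fill} and \ref{pinch}, $\omega$ is bounded. Write $F_j(\xi)=\xi+b_j+E_j(\xi)$, where $b_j$ is constant and $E_j$ is periodic with mean zero. By \eqref{bers}, $E_j'$ is bounded in $L^2$. So $E_j$ is bounded on $\{d\ge\eta\}$, for each $\eta>0$. The two flat cylinders $|\Im(w-b_j)|<\pi m_j/2$ leave two gaps in $\TT$, with signed heights $\delta$ and $\delta'$ satisfying $\delta+\delta'=\pi\omega$. Since the annuli $\Omega_j/\langle g\rangle$ are disjoint, $\delta$ and $\delta'$ are bounded below. Hence they are bounded.

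Take times $t_k\to\infty$ along which both converge, and consider the gap $\delta$. Translate $w$ so that this gap runs from $\Im w=-\delta$ to $\Im w=0$, with the first cylinder above it. Use the M\"obius coordinate $v=(e^{Lw}-1)/L$ on the sphere. As $L\to0$, it converges to $w$ on compact sets, and $g$ converges to $v\mapsto v+1$. Similarly, translate $\xi$ so that the first strip is $0<\Im\xi<\pi m_1$, and identify this strip with $\Hp$ by $\xi\mapsto(e^{\ell_1\xi}-1)/\ell_1$.

In these coordinates the uniformizing maps of $\Omega_1$ subconverge to a map $v\mapsto v+E(v)$, with $E$ periodic of mean zero. The point $2i$ has injectivity radius bounded below. So the limit is M\"obius by Lemma \ref{thick}, and $E=0$. Thus $\Omega_1$ converges to $\{\Im v>0\}$. In the same way $\Omega_2$ converges to $\{\Im v<-\lim\delta\}$. In particular $\lim\delta\ge0$.

Let $G$ be the geometric limit given by Lemma \ref{geom}. If $\lim\delta>0$, then $G$ is conjugate to a member of $\mathcal G$, and $\lim\delta$ is determined by an element of $G$ and two components of $\Omega(G)$. So $\lim\delta$ lies in a fixed countable set.

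If $\lim\delta=0$, choose a hyperbolic element of the limiting lattice of $\Hp$. It preserves both half-planes, so it is a limit of elements of $H=\Stab(\Omega_1)\cap\Stab(\Omega_2)$. For large $k$, the fixed points of these elements lie on the arc of $\partial\Omega_1-\{0,\infty\}$ that faces the gap $\delta$.

The same statements hold for $\delta'$. If both limits were zero, then for large $k$ the group $H$ would have limit points on both arcs of $\partial\Omega_1-\{0,\infty\}$. Pairs of fixed points are dense among pairs of limit points, so some axis of $H$ would cross the first sheet. This contradicts $\alpha\in\tau$.

The accumulation set of $\omega(t)$ is therefore countable and does not contain $0$. It is also connected, so it is a single point. \eproof

\begin{prop}\label{rates}
If $n\ge3$, then $t^{-1}\log\ell_\alpha\to\frac12(4/n^2-1)$. If $n=2$, then $t\,\ell_\alpha\to2/\omega_\infty$.
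\end{prop}

{\bf Proof:} The first statement follows from Lemma \ref{collar} and Proposition \ref{pinch}. For the second, let $D=m_1-m_2$, $\theta=\Im Z$ and $Q=1+|D|+|\theta|$. Since $c_j=2m_j/Z\to1$, we have
$$\tfrac12m_j(1-c_j^2)=\tfrac14c_j(1+c_j)(Z-2m_j)=\tfrac12(\omega\mp D+i\theta)+o(Q),$$
with the upper sign for $j=1$. By Lemma \ref{collar}, $\dot m_j$ is the real part of this expression, up to $O(\ell_j)$. Together with Corollary \ref{Zdot}, this gives
$$\dot m_1+\dot m_2=\omega+o(Q),\qquad\dot D=-D+o(Q),\qquad\dot\theta=-\theta+o(Q)+O(1).$$
The last two equations show that $D^2+\theta^2$ is bounded. So $Q$ is bounded and $\dot m_1+\dot m_2\to\omega_\infty$. Hence $m_1/t\to\omega_\infty/2$. \eproof

\section{Main Theorems}\label{final}

{\bf Proof of Theorem \ref{main}:} There are no compressible curves on $S$, so the flowline is defined for all $t\ge0$. Part (3) is Proposition \ref{rates}, and the statement about $\phi_t$ is Lemma \ref{thick}.

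We next prove that $Y_t$ converges. The curves of $\tau$ have lengths tending to zero, and all other simple curves have lengths bounded below. So, modulo the stabilizer of $\tau$, the path $Y_t$ is precompact in the completion and accumulates only on $\mathcal S_\tau$. For large $t$, its nearest point projection to $\overline{\mathcal S_\tau}$ is a continuous path in $\mathcal S_\tau$, at distance $o(1)$ from $Y_t$. For a component $\Sigma$ of $S-\tau$, let $\Sigma_t\in\Teich(\Sigma)$ be the corresponding factor of this path. It stays in a thick part of $\Teich(\Sigma)$. On $\Sigma$ it has the same geometric limits as $Y_t$, and asymptotically the same lengths of non-peripheral curves. It is enough to show that each $\Sigma_t$ converges.

Suppose that $\Sigma$ is isotopic to a component of $W$. Its non-peripheral simple curves have valence two, by Lemma \ref{cross}. By Proposition \ref{window} their lengths converge to positive limits, so $\Sigma_t$ converges.

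Otherwise no non-peripheral closed curve in $\Sigma$ is cylindrical. An accumulation point of $\Sigma_t$ in moduli space is a component of $\Omega(G)/G$, for a group $G$ as in Lemma \ref{geom}. If $\Omega(G)$ consisted of two disks coming from $S$, then Lemma \ref{geom}(2) would produce a non-peripheral cylindrical curve in $\Sigma$. So $G$ is conjugate to a member of $\mathcal G$. The accumulation set of $\Sigma_t$ in moduli space is thus countable, compact and connected, and so is a single point. The path is continuous and the mapping class group acts properly discontinuously, so $\Sigma_t$ converges in $\Teich(\Sigma)$. This proves (1).

We turn to (2). If $\gamma\in\tau$, then $|L_\gamma|\le3\ell_\gamma\to0$. If $\gamma\notin\tau$ is disjoint from $\tau$, then its geodesic stays in a fixed thick part. So $c_\gamma\to1$ and $\Re L_\gamma\to\ell_\gamma(\hat Y)$.

Finally suppose that $\gamma$ crosses $\alpha\in\tau$, and choose a lift of $\gamma$ that crosses the first sheet of $\alpha$. Its endpoints $a,b\in\CC^*$ are separated by the Jordan curve $J$ formed by the first two sheets of $\alpha$ and the points $0,\infty$. On these sheets $h_j'\to2/n$ uniformly, by Lemma \ref{collar} and Proposition \ref{pinch}. By Koebe's theorem there is a $\nu>0$ such that, for large $t$, each finite point $z\in J$ is at distance at least $\nu|z|$ from the limit set.

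The Euclidean segment from $a$ to $b$ meets $J$ at some point $z$. Then $|a|\le|a-z|+|z|\le(1+1/\nu)|a-b|$, and likewise for $b$. So the highest point $q$ of the geodesic in $\Hs$ from $a$ to $b$ lies within a bounded distance of the axis of $\alpha$. The radius of the Margulis tube about this axis tends to infinity, and the holonomy of $\gamma$ moves the tube off itself. Hence the distance by which it translates $q$ tends to infinity. \eproof

\noindent{\bf Proof of Theorem \ref{compressible}:} By Corollary \ref{incomp} the maximal time $T$ is finite. By \eqref{neck}, a compressible curve that is short at time $t$ satisfies $\ell^2\ge30(T-t)$. By Lemma \ref{collar}, the integral of $\|\phi_t\|^2$ over its collar is $O(|c|^4\ell)=O(\ell^{-3})$. Outside these collars $\|\phi_t\|$ is bounded, by Theorem \ref{facts}(2). Therefore
$$\|\phi_t\|_2\le C+C(T-t)^{-3/4}.$$
So the flowline has finite Weil-Petersson length and converges in the completion. The limit is not in $\Teich(S)$, because $T$ is maximal.

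By Lemma \ref{collar}, a short incompressible curve satisfies $\dot\ell/\ell\ge-6$, so it cannot become a node in finite time. Every node is therefore compressible, and \eqref{neck} gives $\ell_\alpha(Y_t)^2\sim4\pi^2(T-t)$. \eproof

\end{document}
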